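\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\NP}{\textsf{NP}}
\newcommand{\Gap}{\textsc{Gap}}
\newcommand{\esat}{e_{\mathrm{SAT}}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\lit}{lit}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Time Hierarchy for Approximation Resistant Predicates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

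\maketitle

\begin{abstract}
  A predicate is \emph{approximation resistant} if it is \NP-hard to do
  better than a random assignment on almost satisfiable instances.  We
  show that resistant predicates can have subexponential complexity, and
  that they form an infinite hierarchy.  For every $m\ge2$ and
  $\epsilon>0$ there is a resistant Boolean predicate for which the random
  assignment can be beaten in time $2^{n^{1/m+\epsilon}}$, but not in time
  $2^{n^{1/m-\epsilon}}$.  Over larger alphabets, every rational number in
  $(0,1/2]$ is the exact exponent of a resistant predicate.  The
  algorithms and the \NP-hardness are unconditional.  The time lower
  bounds assume that SAT requires time $2^{L^{1-o(1)}}$ on inputs of
  length $L$.
\end{abstract}

\section{Introduction}

A \emph{constraint satisfaction problem} (CSP) asks for an assignment to
$n$ variables that satisfies as many as possible of a list of local
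constraints.  In this paper every constraint applies one fixed predicate
$P:\Sigma^k\to\{0,1\}$ to $k$ literals.  The alphabet $\Sigma$ is $\bits$
or, more generally, $\bits^b$.  A random assignment satisfies an expected
fraction $\hat P(\emptyset)=|P^{-1}(1)|/|\Sigma|^k$ of the constraints.

H{\aa}stad \cite{Has01} discovered that for \textsc{Max 3-Lin} and
\textsc{Max 3-Sat} it is \NP-hard to improve on this by any constant, even
on almost satisfiable instances.  Such predicates are called
\emph{approximation resistant}, and much work has gone into identifying
them.  Chan \cite{Cha16} proved resistance for predicates containing a
pairwise independent subgroup.  Under the Unique Games Conjecture (UGC)
\cite{Kho02}, any pairwise independent distribution suffices \cite{AM09},
and resistance is governed by a semidefinite program (SDP) \cite{Rag08}.
Under the same assumption, Austrin and Khot \cite{AK13} characterized
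resistance for even predicates on $k$-partite instances, and Khot,
Tulsiani and Worah \cite{KTW14} characterized a two-sided form of it for
all Boolean predicates.  A proof of the UGC has recently been announced
\cite{Ope26}.

These results separate polynomial time from \NP-hardness.  They do not say
how much time it takes to beat the random assignment for a resistant
predicate.  In the classical cases the answer is known.  By the almost
linear size PCP of Moshkovitz and Raz \cite{MR10}, beating the random
assignment for \textsc{Max 3-Lin} is essentially as hard as solving SAT
instances of the same size.  Pairwise independence implies linear degree
lower bounds for sum-of-squares \cite{BCK15}.  Potechin \cite{Pot19}
remarked that such lower bounds covered all the resistant predicates known
before his work, though not the one he constructed.

On the other hand, the general characterizations go through Unique Games,
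which has a subexponential algorithm \cite{ABS15}.  This leaves two
possibilities.  Either every resistant predicate is as hard as
\textsc{Max 3-Lin} and the present reductions are wasteful, or
approximation resistance comes in different strengths.

\subsection{Our Contribution}

We show that the second possibility holds, and we determine the complexity
of an infinite family of examples.

\begin{definition}
  $\Gap_\delta(P)$ is the problem of distinguishing instances in which a
  $1-\delta$ fraction of the constraints can be satisfied from instances
  in which at most a $\hat P(\emptyset)+\delta$ fraction can be.  The
  predicate $P$ is \emph{approximation resistant} if $\Gap_\delta(P)$ is
  \NP-hard for every $\delta>0$.
\end{definition}

\begin{definition}
  The \emph{exponent} $e(P)$ is the infimum of all $\alpha>0$ for which
  there is a $\delta>0$ such that $\Gap_\delta(P)$ on $n$ variables has a
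  randomized algorithm running in time $2^{n^\alpha}$ times a polynomial
  in the input size.
\end{definition}

Similarly, let $\esat$ be the infimum of all $\alpha$ such that
satisfiability of CNF formulas of length $L$ has a randomized algorithm
running in time $2^{O(L^\alpha)}$.  The \emph{Satisfiability Hypothesis}
(SH) of Stearns and Hunt \cite{SH90}, in its randomized form, says that
$\esat=1$.  Under SH, parity has exponent $1$.  We are not aware of any
earlier resistant predicate with a bound $e(P)<1$.  Our main results are
the following.

\begin{theorem}\label{thm:boolean}
  For every integer $m\ge2$ and every $\epsilon>0$ there is an
  approximation resistant predicate $P:\bits^k\to\{0,1\}$ with
  \[
    \frac{\esat}{m}\;\le\; e(P)\;\le\;\frac1m+\epsilon .
  \]
\end{theorem}

\begin{theorem}\label{thm:large}
  For every rational $\alpha\in(0,1/2]$ there is an approximation
  resistant predicate $P$ over an alphabet $\bits^b$ with
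  $\alpha\cdot\esat\le e(P)\le\alpha$.  In particular, $e(P)=\alpha$
  under SH.
\end{theorem}

Both theorems are unconditional, and neither uses the UGC.  The predicates
are explicit.  The algorithms find an assignment that beats the random one
by a constant.  The hardness is two-sided: in the soundness case every
assignment has value $\hat P(\emptyset)\pm\delta$.

As soon as $\esat>0$, Theorem~\ref{thm:boolean} shows that resistant
Boolean predicates have infinitely many different exponents.  Under SH it
also limits the efficiency of hardness proofs.  There is no constant $c$
such that the resistance of every resistant Boolean predicate can be
proved by reductions from SAT that output $L^c$ variables.  So the
polynomial blow-up in the proofs of \cite{Rag08,KTW14} cannot be replaced
by an almost linear one, or by any one fixed polynomial.

\subsection{Proof Ideas}

Consider first a toy problem with exponent $1/2$.  Each variable holds an
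\emph{outer} bit and an \emph{inner} bit.  There are parity equations on
the outer bits.  There are also parity equations on the inner bits, and
each of these comes with the promise that its three variables have the
same outer bit.  Given that almost all equations and promises can be
satisfied, the goal is to gain an advantage on either family of equations.

\paragraph{Algorithm.}
The promises form a graph.  The decomposition of Arora, Barak and Steurer
\cite{ABS15} cuts it into pieces, on each of which we can list a small
number of candidates for the outer bits.  If about $\sqrt n$ pieces carry
much of the weight, we try all combinations of their candidates and gain
on the outer equations.  Otherwise a typical piece has at most about
$\sqrt n$ variables.  Most inner equations lie inside a piece, so we solve
them piece by piece.  Nesting $m$ levels gives the exponent $1/m$.
Arranging the levels around a cycle gives the other rationals, with an
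entropy inequality in place of the counting.

\paragraph{Hardness.}
Take a hard system of parity equations on $L$ variables, and create a
variable for each pair $(i,j)$.  Its outer bit is meant to be the value of
$i$ and its inner bit the value of $j$.  Outer equations vary $i$, and
inner equations vary $j$ with $i$ fixed.  This gives $L^2$ variables, and
an advantage on either family is an advantage on the original system.

\paragraph{Source of the various complications.}
Two things separate the toy problem from Theorem~\ref{thm:boolean}.

\begin{description}
\item[One bit per variable.]  A Boolean variable has to play all the
  roles.  We let it equal the outer bit, except in a rare \emph{mode} where
  it equals the inner bit.  Now the decomposition cuts many more
  constraints than there are in the rare mode, and it could cut exactly
  those.  To prevent this, we put the bits that select the mode into
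  parity equations of their own.  Any correlation between the mode and a
  quantity we can compute then yields an advantage through an SDP.

\item[One predicate and no promise.]  We build a predicate around a
  \emph{core}, which consists of a promise and a cubic objective.  The
  predicate tolerates a broken promise only if three auxiliary bits take
  one special value, and an SDP can exploit that value.  In the hard
  instances the auxiliary bits come from independent parity equations, so
  that they look uniform in the soundness case.  Building a predicate
  around a core with prescribed solutions is also the plan in
  \cite{Pot19}, where the mechanism is different.
\end{description}

\subsection{Discussion}

\paragraph{On intermediate complexity.}
Barak \cite{Bar17} drew attention to the question of whether constraint
satisfaction can have complexity strictly between polynomial and
exponential.  For exact satisfiability over a finite domain, every
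\NP-complete CSP is subexponential only if 3-SAT is \cite{JLR17}.  For
approximation, Unique Games gives intermediate problems
\cite{ABS15,KMS18}, but the known upper and lower exponents are far apart.
Tight subexponential bounds are known when the instances are required to
be dense \cite{FLP16,MR17}.  To our knowledge, ours are the first fixed
CSPs whose approximation on unrestricted instances has a determined
exponent strictly between $0$ and $1$.

\paragraph{On the hypothesis.}
Recent preprints announce a refutation of the Exponential Time Hypothesis,
with running time $2^{O(N/\sqrt{\log N})}$ on $N$ variables (see
\cite{KKN26,MIT26}).  Such a bound is consistent with SH, which is all
that our matching lower bounds need.

\paragraph{On the remaining exponents.}
We do not know whether a predicate can have exponent in $(1/2,1)$, or
whether a single resistant predicate can have exponent $0$ when
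$\esat>0$.  In the Boolean case we obtain only exponents close to $1/m$.
Our Boolean predicates have very large arity and are not even, so the
question remains open for the class studied in \cite{AK13}.

\subsection{Outline}

Section~\ref{sec:notation} fixes notation and collects the tools.  The
predicates are defined in Section~\ref{sec:predicates}.  We prove the
upper bounds on $e(P)$ in Section~\ref{sec:algorithm}, and resistance and
the lower bounds in Section~\ref{sec:hardness}.

\section{Notation and definitions}
\label{sec:notation}

\subsection{Instances and fractional assignments}

A \emph{literal} is a variable multiplied coordinatewise by a fixed
element of $\Sigma=\bits^b$.  An instance is a multiset of constraints,
each of which places literals of $k$ distinct variables in the $k$
\emph{positions} of $P$.  We write $\E_C$ for the average over
constraints, and $x(C)$ for the values that an assignment $x$ gives to the
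literals of $C$.

Functions of bits are identified with multilinear polynomials.  A
\emph{fractional assignment} $\psi$ gives every bit a value in $[-1,1]$.
Rounding the bits independently with these means satisfies an expected
fraction $\E_CP(\psi(C))$ of the constraints.  For an upper bound on
$e(P)$ it therefore suffices to sample, on every $(1-\delta)$-satisfiable
instance, a $\psi$ for which this fraction exceeds $\hat P(\emptyset)$ by
a constant in expectation.

We assume that $n$ is larger than any constant in the discussion, since
smaller instances can be solved exactly.  As usual, we ignore the
arbitrarily small errors made in solving SDPs and computing eigenvectors.

\subsection{Hardness of linear equations}

Our only source of hardness is H{\aa}stad's three-query test, applied to
the Label Cover instances of Moshkovitz and Raz.

\begin{theorem}[\cite{Has01,MR10}]\label{thm:lin}
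  For every $\delta>0$ there are a finite set $\Lambda$ and a polynomial
  time reduction with the following properties.  Given a CNF formula of
  length $L$, it outputs a set $\V$ of $L^{1+o(1)}$ Boolean variables, a
  set $U$, distinct literals $\ell(u,f)$ for $u\in U$ and
  $f\in\bits^\Lambda$, and a distribution $\D$ on triples of literals
  $(\ell_1,\ell_2,\ell_3)$.
  \begin{enumerate}
  \item The first literal is $\ell_1=\ell(u,f)$, where $f$ is uniform and
    independent of $u$.  Negating any two of the three literals preserves
    $\D$.
  \item If the formula is satisfiable, there are a map
    $\lab:U\to\Lambda$ and an assignment $x$ with
    $x(\ell(u,f))=f(\lab(u))$ for all $u,f$, such that
    $x(\ell_1)x(\ell_2)x(\ell_3)=1$ with probability at least $1-\delta$.
  \item If the formula is unsatisfiable, then
    $|\E h_1(\ell_1)h_2(\ell_2)h_3(\ell_3)|\le\delta$ for all functions
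    $h_1,h_2,h_3$ from literals to $[-1,1]$ with $h_2(-\ell)=-h_2(\ell)$.
  \end{enumerate}
\end{theorem}

Here $\ell(u,\cdot)$ is the folded long code of a vertex on the projected
side.  Item~3 is usually stated for one assignment, but the usual proof
gives this form.  On an edge with projection $\pi$, the expectation is
$\sum_S\hat h_1(\pi_2(S))\hat h_2(S)\hat h_3(S)(1-2\delta)^{|S|}$, where
$\pi_2(S)$ is the set of labels with an odd number of preimages in $S$.
Only sets $S$ of odd size contribute.  Cauchy--Schwarz removes $h_3$, and
a labeling is decoded from $h_1$ and $h_2$.

\subsection{Analytic Tools}

The first tool is linear rounding, in the style of \cite{CW04,Has05}.
Gaussian vectors may have nonzero mean and may be degenerate.

\begin{lemma}\label{lem:linear}
  For all $k$ and $B$ there are $K_0,\lambda_0>0$ such that the following
  holds.  Let $A=A_1+\dots+A_k$ be a multilinear polynomial, with $A_d$
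  homogeneous of degree $d$, whose coefficients have total absolute value
  at most $B$.  Let $Z$ be a Gaussian vector with $\E Z_v^2=1$ for all
  $v$, and suppose that $0<\lambda\le\lambda_0$ and
  \[
    \lambda^2\E[A_1(Z)+A_2(Z)]-\lambda^3\E A_3(Z)\ge K_0\lambda^4 .
  \]
  Then we can sample in polynomial time a $\psi\in[-1/2,1/2]^n$ with
  $\E A(\psi)\ge\lambda^{10}$.
\end{lemma}

\begin{proof}
  Let $\bar Z=\E Z$.  If $|A_1(\bar Z)|\ge\lambda^4$, one of
  $\psi=\pm\lambda^5\bar Z$ has
  $A(\psi)\ge\lambda^9-B\lambda^{10}\ge\lambda^{10}$.  Otherwise,
  \[
    \E A(-\lambda Z)=\lambda^2\E[A_1(Z)+A_2(Z)]-\lambda^3\E A_3(Z)
    \pm O(\lambda^4).
  \]
  Let $\psi$ be $-\lambda Z$ clipped to $[-1/2,1/2]$.  Each coordinate is
  clipped with probability $e^{-\Omega(1/\lambda^2)}$.  By Cauchy--Schwarz
  on each monomial, clipping changes the expectation by $O(\lambda^4)$.
  So $\E A(\psi)\ge\lambda^4$ if $K_0$ is large enough.
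\end{proof}

The second tool is the decomposition of \cite{ABS15}.  We need it with
vertex weights and signs, so we include their argument in that setting.
Let $V$ have size $n$, put $N=2n$, and let $\pi$ be a probability
distribution on $V$ with $\pi(v)\ge1/N$ for all $v$.  Write
$\|f\|_\pi^2=\sum_v\pi(v)f(v)^2$.  A \emph{signed graph} $G$ is a multiset
of edges $e=\{v,v'\}$ with signs $s_e$ and weights $w_e\ge0$, such that the
total weight at each $v$ is at most $\pi(v)$.  The \emph{energy} of $f$ is
$\En_G(f)=\sum_e w_e(f(v)-s_ef(v'))^2$.

\begin{lemma}\label{lem:decomp}
  For all $\epsilon,\kappa\in(0,1)$ there is a $K$ such that the following
  holds.  Given $G$ and a partition $\Pi$ of $V$, we can compute in
  polynomial time a refinement $\Pi'$ of $\Pi$, and for each $B\in\Pi'$ a
  description of a list $\Li_B$ of $2^{O(n^\epsilon\log n)}$ functions
  $B\to[-1,1]$, with these properties.
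  \begin{enumerate}
  \item The edges cut by $\Pi'$ but not by $\Pi$ have total weight at most
    $\kappa$.
  \item For every $x\in\bits^V$ there is an $f$ with $f|_B\in\Li_B$ for all
    $B$ and $\|f-x\|_\pi^2\le K\En_G(x)+1/n$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Put $\eta=\kappa^2\epsilon^3/1024$.  For a piece $B$, let $\Delta$ be the
  operator on $L^2(B,\pi)$ whose quadratic form is the energy of the edges
  inside $B$.  Its eigenvalues lie in $[0,2]$.  Suppose that more than
  $N^\epsilon$ of them are at most $\eta$.  We show how to split $B$.

  Let $\Delta^+$ be the same operator with all signs set to $1$, and let
  $\Gamma=I-\Delta^+/2$.  This is a positive semidefinite Markov operator,
  and its entries dominate those of $I-\Delta/2$ in absolute value.  For
  $t=\lfloor\epsilon\ln N/(4\eta)\rfloor$ we get
  \[
    \tr\Gamma^{2t}\ge\tr(I-\Delta/2)^{2t}\ge N^\epsilon e^{-2\eta t}
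    \ge N^{\epsilon/2}.
  \]
  Take norms with respect to $\pi_B=\pi/\pi(B)$, and let
  $h_v=\one_v/\pi_B(v)$.  Since
  $\sum_v\pi_B(v)\|\Gamma^th_v\|^2=\tr\Gamma^{2t}$, some $v$ has
  $\|\Gamma^th_v\|^2\ge N^{\epsilon/2}$.  Also $\|h_v\|^2\le N$.  Hence for
  some $s<t$ the function $h=\Gamma^sh_v$ satisfies
  $\|\Gamma h\|^2\ge N^{-1/t}\|h\|^2$.  It is nonnegative, has mean $1$ and
  has $\|h\|^2\ge N^{\epsilon/2}$.  As $\Gamma\succeq\Gamma^2$,
  \[
    \ip{h,\Delta^+h}\le2(1-N^{-1/t})\|h\|^2\le(16\eta/\epsilon)\|h\|^2 .
  \]
  The function $h'=\max(h-\|h\|^2/4,0)$ has $\|h'\|^2\ge\|h\|^2/2$ and
  $\ip{h',\Delta^+h'}\le\ip{h,\Delta^+h}$.  Its support has $\pi_B$-measure
  at most $4/\|h\|^2\le N^{-\epsilon/4}$.  By Cheeger's sweep argument,
  some nonempty level set $S$ inside this support is joined to
  $B\setminus S$ by edges of weight at most
  $8\sqrt{\eta/\epsilon}\,\pi(S)$.

  Split $B$ into $S$ and $B\setminus S$, and repeat while possible.  A
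  vertex lies in the small part $S$ at most $4/\epsilon$ times, because all
  pieces have weight at least $1/N$.  So the total weight cut is at most
  $(4/\epsilon)\cdot8\sqrt{\eta/\epsilon}=\kappa$.

  In each final piece, the eigenvectors with eigenvalue at most $\eta$ span
  a space of dimension at most $N^\epsilon$.  Let $\Li_B$ be a $(1/n)$-net
  of the unit ball of this space, with values clipped to $[-1,1]$.
  Projecting $x$ to these spaces has total squared error at most
  $\En_G(x)/\eta$.  This gives item~2 with $K=2/\eta$.
\end{proof}

\subsection{An Entropy Inequality}

For integers $r\ge1$ and $m\ge2r$, and for $j\in\Z_m$, define the cyclic
intervals
\[
  I_j=\{j,\dots,j+r-1\},\qquad S_j=\{j+r,\dots,j+m-r\}.
\]
Note that $i\in S_j$ if and only if $I_i\cap I_j=\emptyset$.  Inequalities
like the next one are used to compute broadcast rates of cyclic graphs in
index coding \cite{BKL10}.

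\begin{lemma}\label{lem:entropy}
  For any finitely supported random variables $(Y_i)_{i\in\Z_m}$ there is a
  $j$ with
  \[
    H\bigl(Y_j\mid(Y_i)_{i\in S_j}\bigr)\le
    \frac rm\,H\bigl((Y_i)_{i\in\Z_m}\bigr).
  \]
\end{lemma}

\begin{proof}
  Let $c$ be the average of the left hand side over $j$.  Let $H_d$ be the
  average joint entropy of $d$ cyclically consecutive variables.  The
  increment $H_{d+1}-H_d$ is the average of
  $H(Y_j\mid Y_{j+1},\dots,Y_{j+d})$, so it is nonincreasing in $d$.  Put
  $d_0=|S_j|=m-2r+1$.  The interval $\{j,\dots,j+m-r\}$ has length $d_0+r$
  and contains both $j$ and $S_j$, so $H_{d_0+r}-H_{d_0}\ge c$.  Hence every
  increment before $d_0$ is at least $c/r$.  Since $H_1\ge c$, we obtain
  $H_m\ge H_{d_0+r}\ge c+(d_0-1)c/r+c=cm/r$.
\end{proof}

\section{The Predicates}
\label{sec:predicates}

\subsection{From Cores to Predicates}

A \emph{core} is a pair $(F,Q)$.  Here $F$ is a set of bit strings $x$ of a
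fixed length, and $Q$ is a homogeneous multilinear cubic polynomial with
dyadic coefficients and $|Q(x)|\le1/2$.  Given a power of two
$\beta\le1/4$ and three further bits $y$, define
\begin{equation}\label{eq:W}
  W(x,y)=\bigl(1-Q(x)-\beta\one_F(x)\bigr)\prod_{i=1}^3(1-y_i)
  +\beta\one_F(x)(1+y_1y_2y_3).
\end{equation}
Call $(x,y)$ \emph{legal} if $x\in F$ and $y_1y_2y_3=1$, and
\emph{flagged} if $y=(-1,-1,-1)$.  Then $0\le W\le12$, and $W>0$ exactly on
the legal and the flagged points.  The terms of degree $1$ and $2$ in
$\prod_i(1-y_i)$ form the polynomial
\[
  q(y)=y_1y_2+y_1y_3+y_2y_3-y_1-y_2-y_3 .
\]
It equals $6$ on flagged points and $0$ on legal points, and it is always
at least $-2$.

Choose $t$ such that $2^tW/16$ is integer valued, and let $R\ge1$.  Let $z$
consist of $t$ blocks, each made of $R$ triples of bits.  Let
$s(z)\in\{0,\dots,2^t-1\}$ be the number whose $i$th binary digit is $1$
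exactly when block $i$ has product $-1$.  The predicate is
\[
  P(x,y,z)=1\quad\Longleftrightarrow\quad s(z)<2^tW(x,y)/16 .
\]

\begin{lemma}\label{lem:wrap}
  The predicate $P$ has the following properties.
  \begin{enumerate}
  \item If $P(x,y,z)=1$ then $(x,y)$ is legal or flagged.  If $(x,y)$ is
    legal and every triple of $z$ has product $1$, then $P(x,y,z)=1$.
  \item $P=W/16+\sum_{\emptyset\ne J\subseteq[t]}P_J(x,y)\chi_J(z)$, where
    $|P_J|\le1$ and $\chi_J$ is the product of all bits in the blocks in
    $J$.
  \item $\E_{y,z}P(x,y,z)=(1-Q(x))/16$ for uniform $y,z$.  In particular
    $\hat P(\emptyset)=1/16$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Item~1 follows from the description of the support of $W$.  Item~2 is the
  Fourier expansion of $P$ in the block products, using that $s(z)$ is
  uniform when $z$ is.  For item~3, both $\prod_i(1-y_i)$ and
  $1+y_1y_2y_3$ have mean $1$.
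\end{proof}

\subsection{The Boolean Core}
\label{sec:boolcore}

Fix $m\ge2$ and decreasing powers of two $p_1,\dots,p_{m-1}$ with
$p_j\le2^{-j}$.  They are specified in Section~\ref{sec:setup}.  For a
large enough $r$, choose disjoint sets
$M_1,\dots,M_{m-1}\subseteq\bits^r$, the \emph{modes}.  We require that
$M_j$ has density $p_j$ and is invariant under negating the first
coordinate.

Take a rooted tree of depth $m-1$ in which each internal node $\nu$ has six
children $(\nu,i,s)$, for $i\in[3]$ and $s\in\bits$.  Let $T$ be the number
of nodes, and write $j(\nu)$ for the depth of the children of $\nu$.  The
core has bits $a_S,b_S,c_S$ for every nonempty $S\subseteq[r]$, and a bit
$x_\nu$ for every node.  The bit of the root is identified with
$a_{\{1\}}$.

The set $F$ consists of the strings for which some $g\in\bits^r$ satisfies
the following conditions.
\begin{itemize}
\item For every $S$, we have $a_S=\prod_{i\in S}g_i$ and $a_Sb_Sc_S=1$.
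\item If $g\notin M_{j(\nu)}$, all six children of $\nu$ have the value
  $x_\nu$.
\item If $g\in M_{j(\nu)}$, there is a $\zeta\in\bits^3$ with
  $\zeta_1\zeta_2\zeta_3=1$ and $x_{\nu,i,s}=s\zeta_i$ for all $i,s$.
\end{itemize}
Put $d_{\nu,i}=(x_{\nu,i,1}-x_{\nu,i,-1})/2$, and let
\[
  Q=\theta\Bigl(\sum_Sa_Sb_Sc_S+\sum_\nu d_{\nu,1}d_{\nu,2}d_{\nu,3}\Bigr),
\]
where $\theta\le1$ is a power of two small enough that $|Q|\le1/2$.

The triples $(y_1,y_2,y_3)$, $(a_S,b_S,c_S)$ and
$(d_{\nu,1},d_{\nu,2},d_{\nu,3})$ are the \emph{gadgets}, and their members
are the \emph{gadget forms}.  On a legal point, the product of any two
forms in a gadget equals the third.

\begin{lemma}\label{lem:forms}
  Let $\nu$ be an internal node and $j=j(\nu)$.  On legal points, each of
  the following functions equals a linear combination of gadget forms:
  \begin{enumerate}
  \item $\one[g\in M_j]-p_j$;
  \item $x_{\nu,i,s}\,x_{\nu,i',s'}-(1-p_j)$, for $i\ne i'$;
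  \item $s_1s_2s_3\,x_{\nu,1,s_1}x_{\nu,2,s_2}x_{\nu,3,s_3}-p_j$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Every function of $g$ with mean zero is a linear combination of the
  $a_S$.  This gives item~1.  The product in item~2 equals
  $1-\one[g\in M_j]+ss'd_{\nu,i''}$, where $i''$ is the third index.  The
  signed product in item~3 equals
  $\one[g\in M_j]+s_1s_2s_3\one[g\notin M_j]x_\nu$.  Let
  $\nu_0,\dots,\nu_{j-1}=\nu$ be the path from the root, with
  $\nu_l=(\nu_{l-1},i_l,\sigma_l)$.  Since the modes are disjoint,
  \[
    \one[g\notin M_j]\,x_\nu
    =g_1\one[g\notin M_1\cup\dots\cup M_j]
    +\sum_{l=1}^{j-1}\sigma_l\,d_{\nu_{l-1},i_l}.
  \]
  The first term on the right is a function of $g$ with mean zero.
\end{proof}

\subsection{The Cyclic Core}

Write $\alpha=r/m$ with $m\ge2r$.  A symbol now has $m+1$ bits, indexed by
$\Z_m\cup\{*\}$.  The core has $2m+1$ positions, named $o$ and $o_j',o_j''$
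for $j\in\Z_m$.  It reads the bits indexed by $\Z_m$, and we write $o[i]$
for bit $i$ in position $o$.  The set $F$ is defined by the conditions
\[
  o[j]\,o_j'[j]\,o_j''[j]=1
  \qquad\text{and}\qquad
  o[i]=o_j'[i]=o_j''[i]\quad\text{for all }i\in S_j,
\]
for every $j$.  The objective is
$Q=\theta\sum_jo[j]\,o_j'[j]\,o_j''[j]$, with a power of two
$\theta\le1/(2m)$.  Each bit of $y$ and $z$ is the $*$-bit of a position of
its own.  The predicate of Theorem~\ref{thm:large} is obtained by taking
$\beta=1/4$ and $R=1$.

\section{Algorithm}
\label{sec:algorithm}

Sections~\ref{sec:round}--\ref{sec:full} treat the Boolean core.  Fix $m$
and $\epsilon\in(0,1)$.  Instead of $P$ we work with
$W_0=(1-Q(x))\prod_i(1-y_i)$, which does not depend on $\beta$, $t$ or $R$.
Given an instance, let
\[
  A(\psi)=\E_CW_0(\psi(C))-1 .
\]
Its homogeneous parts of low degree are
\begin{equation}\label{eq:low}
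  A_1+A_2=\E_C\,q(y),\qquad A_3=-\E_C\bigl[y_1y_2y_3+Q(x)\bigr],
\end{equation}
where $x$ and $y$ stand for the values in the positions of $C$.

\begin{proposition}\label{prop:main}
  For a suitable choice of $p_1,\dots,p_{m-1}$ there are
  $\gamma,\delta\in(0,1)$, depending only on the core, such that the
  following holds.  Suppose that some assignment $x^*$ makes a $1-\delta$
  fraction of the constraints legal or flagged.  Then in time
  $2^{n^{1/m+\epsilon}}$ times a polynomial we can sample a
  $\psi\in[-1/2,1/2]^n$ with $\E A(\psi)\ge\gamma$.
\end{proposition}

The upper bound in Theorem~\ref{thm:boolean} follows from this.  Choose
$\beta\le\gamma/32$, then $t$, and then $R$ such that
$(1+8^{-R})^t-1\le\gamma/64$.  This defines $P$.  By Lemma~\ref{lem:wrap},
the proposition applies to every $(1-\delta)$-satisfiable instance.  On
points with coordinates in $[-1/2,1/2]$ we have $|W-W_0|\le8\beta$ and
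$|P-W/16|\le\gamma/64$.  Therefore
\[
  \E_\psi\E_CP(\psi(C))\ge\frac{1+\gamma-\gamma/4}{16}-\frac\gamma{64}
  =\hat P(\emptyset)+\frac\gamma{32}.
\]

Until the end of Section~\ref{sec:full}, the constants in $O(\cdot)$ depend
only on the core.

\subsection{Rounding the SDP}
\label{sec:round}

We use the relaxation in Figure~\ref{fig:sdp}, with several different
linear objectives.  The assignment $x^*$ gives a feasible solution.

\begin{figure}[ht]
  \centering
  \fbox{\parbox{0.93\textwidth}{
    \textbf{Variables:} a unit vector $\mathbf u_0$; a unit vector
    $\mathbf u_v$ for each variable $v$, with
    $\mathbf u_{-v}=-\mathbf u_v$; and for each constraint $C$, a
    distribution $\mu_C$ on the values of the literals in the positions of
    $x$ and $y$.

    \medskip
    \textbf{Subject to:} $\E_{\mu_C}[\ell]=\ip{\mathbf u_0,\mathbf u_\ell}$
    and $\E_{\mu_C}[\ell\ell']=\ip{\mathbf u_\ell,\mathbf u_{\ell'}}$ for
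    all such literals $\ell,\ell'$ of $C$, and
    $\E_C\,\mu_C(\text{legal or flagged})\ge1-\delta$.
  }}
  \caption{The SDP relaxation.}
  \label{fig:sdp}
\end{figure}

Call a feasible solution \emph{$\tau$-tame} if
$\E_C\,\mu_C(\text{not legal})\le\tau$ and
$\E_C|\E_{\mu_C}\varphi|\le\tau$ for every gadget form $\varphi$.  Any
other solution gives an advantage in polynomial time.

\begin{lemma}\label{lem:tame}
  For every $\tau>0$ there are $\delta,\gamma_1>0$ such that, given a
  feasible solution which is not $\tau$-tame, we can sample in polynomial
  time a $\psi\in[-1/2,1/2]^n$ with $\E A(\psi)\ge\gamma_1$.
\end{lemma}

\begin{proof}
  Let $Z_v=\ip{\mathbf u_0,\mathbf u_v}+\ip{\mathbf g,\mathbf u_v^\perp}$,
  where $\mathbf g$ is a standard Gaussian vector and $\mathbf u_v^\perp$
  is the part of $\mathbf u_v$ orthogonal to $\mathbf u_0$.  Then $Z(C)$
  has the same first and second moments as $\mu_C$.  Put
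  \[
    \eta=\E_C\,\mu_C(\text{flagged}),\qquad
    \Xi=\sum_\varphi\E_C\bigl(\E_{\mu_C}\varphi\bigr)^2,
  \]
  where the sum is over the gadget forms.  If $\delta\le\tau/2$, then
  $\eta\ge\tau/2$ or $\Xi\ge\tau^2$.  By \eqref{eq:low},
  $\E[A_1(Z)+A_2(Z)]\ge6\eta-2\delta$.

  Now fix $C$ and a gadget $(\varphi_1,\varphi_2,\varphi_3)$, and let
  $\bar\varphi_i=\E_{\mu_C}\varphi_i\in[-1,1]$.  Since the forms are
  linear, their values at $Z(C)$ are jointly Gaussian, and the expectation
  of their product is
  \[
    \bar\varphi_1\E_{\mu_C}[\varphi_2\varphi_3]
    +\bar\varphi_2\E_{\mu_C}[\varphi_1\varphi_3]
    +\bar\varphi_3\E_{\mu_C}[\varphi_1\varphi_2]
    -2\bar\varphi_1\bar\varphi_2\bar\varphi_3 .
  \]
  On legal points the product of two forms is the third.  Also
  $|\bar\varphi_1\bar\varphi_2\bar\varphi_3|\le\frac13\sum_i\bar\varphi_i^2$.
  So the expectation is at least
  $\frac13\sum_i\bar\varphi_i^2-6\mu_C(\text{not legal})$.  Summing over
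  the gadgets, \eqref{eq:low} gives
  $-\E A_3(Z)\ge\theta\Xi/3-O(\eta+\delta)$.  For small $\lambda$ we
  conclude that
  \[
    \lambda^2\E[A_1(Z)+A_2(Z)]-\lambda^3\E A_3(Z)
    \ge\lambda^2\eta+\lambda^3\theta\Xi/3-O(\lambda^2\delta).
  \]
  This is at least $K_0\lambda^4$ if $\lambda$ is small in terms of $\tau$
  and $\delta\le\lambda^3$.  Now apply Lemma~\ref{lem:linear}.
\end{proof}

A tame solution is useful in a different way: it lets us isolate the
monomials of the tree.  As in the monomial rounding of \cite{AK13}, we
multiply the variables by functions of Gaussian projections.  Let
$h(s)=(e^{-1/2}-\cos s)/2$.  This function is even, satisfies $|h|\le1$,
and has mean zero on a standard Gaussian.  Let $\omega(\rho)$ be the
expectation of $h(G_1)h(G_2)h(G_3)$ for standard Gaussians with all
pairwise correlations equal to $\rho$.  It is continuous in $\rho$, and
\[
  \omega_0:=\omega(1)=e^{-1/2}(1-e^{-1})^3(3+e^{-1})/32>0 .
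\]

For an internal node $\nu$ and $s\in\bits^3$, call
$(\nu,1,s_1),(\nu,2,s_2),(\nu,3,s_3)$ the \emph{$(\nu,s)$-triple}.  For a
partition $\Pi$ of the variables, let $\one^\Pi_{\nu,s}(C)$ indicate that
the three variables of this triple in $C$ lie in one piece.  For
$f\in[-1,1]^n$ define
\[
  D_\Pi(f)=\E_C\sum_\nu\frac{\omega(1-p_{j(\nu)})}{8}\sum_{s\in\bits^3}
  \one^\Pi_{\nu,s}(C)\;s_1s_2s_3\prod_{i=1}^3f(C)_{\nu,i,s_i}.
\]
This is a sum over the pieces of $\Pi$, and each summand depends only on
the restriction of $f$ to its piece.

\begin{lemma}\label{lem:piece}
  Given a $\tau$-tame solution, $\Pi$, $f$ and $0<\lambda\le1/2$, we can
  sample in polynomial time a $\psi\in[-1/2,1/2]^n$ with
  \[
    \E A(\psi)\ge\lambda^3\theta D_\Pi(f)-O(\lambda^4)-o_\tau(1).
  \]
  Here $o_\tau(1)$ depends only on $\tau$ and the core, and tends to $0$
  with $\tau$.
\end{lemma}

\begin{proof}
  Pick an independent standard Gaussian vector $\mathbf g_B$ for each piece
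  $B$, and for $v\in B$ set
  $\psi_v=-\lambda\,h(\ip{\mathbf g_B,\mathbf u_v})f(v)$.  Since $h$ is
  even, the same formula holds for negated literals.  The monomials of
  degree at least $4$ contribute $O(\lambda^4)$.  Those of degree $1$ have
  mean zero.  So do those of degree $2$ or $3$ that meet more than one
  piece, because one of their variables is alone in its piece.

  For a monomial inside one piece, the expected product of the factors $h$
  is a uniformly continuous function of the inner products of its vectors.
  By tameness, these inner products differ from fixed targets by $O(\tau)$
  on average over $C$.  For two members of $(y_1,y_2,y_3)$ or of
  $(a_S,b_S,c_S)$ the target is $0$, since their product is a gadget form
  on legal points.  For two members of a $(\nu,s)$-triple the target is
  $1-p_{j(\nu)}$, by item~2 of Lemma~\ref{lem:forms}.  At the targets, the
  expected product is $0$ in the first case and $\omega(1-p_{j(\nu)})$ in
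  the second.  By Markov's inequality, replacing the inner products by
  their targets changes the total by $o_\tau(1)$.  By \eqref{eq:low}, what
  remains is $\lambda^3\theta D_\Pi(f)$.
\end{proof}

\subsection{Setup for the Algorithm}
\label{sec:setup}

Let $K$ be the constant of Lemma~\ref{lem:decomp} for the parameters
$\epsilon/2$ and $\kappa=1/(28Tm)$.  It depends only on $m$ and $\epsilon$.
Put $p_0=1$, and choose $p_1,\dots,p_{m-1}$ in this order, each small
enough that
\begin{equation}\label{eq:p}
  \omega(1-p_j)\ge\frac{\omega_0}2
  \qquad\text{and}\qquad
  4T\sqrt{Kp_j}\le\frac{\omega_0\,p_{j-1}}{16m}.
\end{equation}
This fixes the core.  Next choose $\lambda$, and then $\tau$, so small that
Lemma~\ref{lem:piece} gives $\E A(\psi)\ge\gamma_2$, for some constant
$\gamma_2>0$, whenever $D_\Pi(f)\ge\omega_0p_{m-1}/(8m)$.  We also take
$\tau$ small enough for the estimates in Section~\ref{sec:full}.  Finally,
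take $\delta$ and $\gamma_1$ from Lemma~\ref{lem:tame}, and let
$\gamma=\min(\gamma_1,\gamma_2)$.

Give each variable $v$ the weight
\begin{equation}\label{eq:pi}
  \pi(v)=\frac1{2n}+\frac1{2T}\sum_\nu
  \Pr_C[\text{$v$ is the variable at node $\nu$}].
\end{equation}
The \emph{depth} of a tree edge is the depth of its lower end.  For
$1\le j\le m-1$ define a signed graph $G_j$ as follows.  For each
constraint and each tree edge of depth at least $j$, join the two
variables at its ends.  The sign is the product of the signs of the two
literals, and the weight is $1/(14T)$ divided by the number of constraints.
A node meets at most seven tree edges, so the weight at $v$ is at most
$\pi(v)$.

Let $\Pi_0$ have a single piece.  For $j=1,\dots,m-1$, let $\Pi_j$ be the
refinement of $\Pi_{j-1}$ that Lemma~\ref{lem:decomp} produces for $G_j$.
Let $\Pi_m$ be the partition into singletons, each with the list $\bits$.
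Recall that $N=2n$.  A piece of $\Pi_{j+1}$ is \emph{heavy} if its weight
is at least $N^{-1/m}$ times the weight of the piece of $\Pi_j$ containing
it.  For $0\le j\le m-1$, let $V_j$ be the union of the heavy pieces of
$\Pi_{j+1}$.

A \emph{$j$-candidate} is a function that vanishes outside $V_j$ and agrees
with a member of $\Li_B$ on each heavy $B\in\Pi_{j+1}$.  A piece of $\Pi_j$
contains at most $N^{1/m}$ heavy pieces.  So the $j$-candidates have
$2^{O(n^{1/m+\epsilon/2}\log n)}$ restrictions to it, and the restrictions
to different pieces of $\Pi_j$ can be chosen independently.

Let $E_0$ be the event that the variable at the root of $C$ lies in $V_0$.
For $j\ge1$, let $E_j$ be the event that for some $\nu$ with $j(\nu)=j$,
the variables at all six children of $\nu$ lie in $V_j$ and in one piece
of $\Pi_j$.

\begin{lemma}\label{lem:heavy}
  There is a $j\in\{0,\dots,m-1\}$ with $\Pr_C[E_j]\ge1/(2m)$.
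\end{lemma}

\begin{proof}
  Call $C$ \emph{intact} if, for every $j$, none of its tree edges of depth
  $j$ is cut by $\Pi_j$.  Such an edge belongs to all of $G_1,\dots,G_j$.
  By item~1 of Lemma~\ref{lem:decomp}, the probability that $C$ is not
  intact is at most $14T\cdot m\kappa=1/2$.

  Suppose that $C$ is intact and no $E_j$ holds.  Then we can descend from
  the root along nodes whose variables $v_0,\dots,v_{m-1}$ satisfy
  $v_j\notin V_j$.  The variables $v_{j-1}$ and $v_j$ lie in the same piece
  of $\Pi_j$.  By induction, the piece of $\Pi_{j+1}$ containing $v_j$ has
  weight less than $N^{-(j+1)/m}$.  For $j=m-1$ this says that
  $\pi(v_{m-1})<1/N$, contradicting \eqref{eq:pi}.
\end{proof}

\subsection{The Rounding Algorithm}
\label{sec:full}

A \emph{test} is one of the following functions $\xi$ from constraints to
$[-1,1]$:
\begin{itemize}
\item the constant function $1$;
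\item for each $j\ge1$, $\nu$ and $s$, the indicator $\xi^j_{\nu,s}$ that
  the variables of the $(\nu,s)$-triple lie in $V_j$ and in one piece of
  $\Pi_j$;
\item for each $0$-candidate $f$, the value that $f$ gives to the literal
  at the root.
\end{itemize}
The algorithm is given in Figure~\ref{fig:alg}.  By the bound on the number
of candidates, it has the running time claimed in
Proposition~\ref{prop:main}.

\begin{figure}[ht]
  \centering
  \fbox{\parbox{0.93\textwidth}{
    \begin{enumerate}
    \item Maximize $\E_C\,\mu_C(\text{not legal})$ over the SDP.
    \item For every test $\xi$, gadget form $\varphi$ and sign, maximize
      $\pm\E_C[\xi(C)\E_{\mu_C}\varphi]$ over the SDP.
    \item If any of these solutions is not $\tau$-tame, round it by
      Lemma~\ref{lem:tame} and stop.
    \item For each $j\ge1$, find the $j$-candidate $f$ that maximizes
      $D_{\Pi_j}(f)$, by exhaustive search in each piece of $\Pi_j$.
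    \item Take the pair $(j,f)$ with the largest value, and round it by
      Lemma~\ref{lem:piece}, using the solution from step~1.
    \end{enumerate}
  }}
  \caption{The algorithm for the Boolean core.}
  \label{fig:alg}
\end{figure}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
  If the algorithm stops in step~3 we are done, so assume that all the
  solutions are tame.  Since $x^*$ is feasible for each of the
  maximizations,
  \begin{equation}\label{eq:planted}
    \Pr_C[x^*(C)\text{ is not legal}]\le\tau
    \qquad\text{and}\qquad
    \bigl|\E_C[\xi(C)\,\varphi(x^*(C))]\bigr|\le\tau
  \end{equation}
  for every test $\xi$ and gadget form $\varphi$.

  We first approximate $x^*$ by candidates.  Apply \eqref{eq:planted} with
  $\xi=1$ to item~1 of Lemma~\ref{lem:forms}.  It shows that $x^*(C)$ is
  legal with $g\in M_l$ with probability at most $p_l+O(\tau)$.  The two
  ends of a tree edge of depth $l$ can differ only in this case, or if
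  $x^*(C)$ is not legal.  Hence
  $\En_{G_j}(x^*)\le\frac4{14}(p_j+O(\tau))\le p_j$.  By
  Lemma~\ref{lem:decomp}, for $j\le m-2$ there is a $j$-candidate $f_j$ with
  $\|f_j-x^*\one_{V_j}\|_\pi\le2\sqrt{Kp_{j+1}}$.  For $j=m-1$ the function
  $f_j=x^*\one_{V_j}$ is itself a candidate.  In both cases
  \eqref{eq:pi} and \eqref{eq:p} give
  \begin{equation}\label{eq:approx}
    \E_C\sum_\nu\bigl|f_j(C)_\nu-(x^*\one_{V_j})(C)_\nu\bigr|
    \le2T\|f_j-x^*\one_{V_j}\|_\pi\le\frac{\omega_0p_j}{16m}.
  \end{equation}

  Let $j$ be given by Lemma~\ref{lem:heavy}.  Suppose that $j=0$.  Take the
  test $\xi$ defined by $f_0$, and the gadget form $\varphi=a_{\{1\}}$,
  which is the bit at the root.  By \eqref{eq:approx},
  \[
    \E_C[\xi(C)\,\varphi(x^*(C))]\ge\Pr[E_0]-\frac{\omega_0}{16m}
    \ge\frac1{4m}>\tau .
  \]
  This contradicts \eqref{eq:planted}, so $j\ge1$.

  Apply \eqref{eq:planted} with the tests $\xi^j_{\nu,s}$ to item~3 of
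  Lemma~\ref{lem:forms}.  This gives
  \[
    D_{\Pi_j}(x^*\one_{V_j})
    =\sum_\nu\frac{\omega(1-p_{j(\nu)})}8\sum_s
     p_{j(\nu)}\E_C\,\xi^j_{\nu,s}(C)\pm O(\tau).
  \]
  All terms in the sum are nonnegative.  When $E_j$ holds, there is a $\nu$
  with $j(\nu)=j$ for which all eight tests $\xi^j_{\nu,s}$ equal $1$.  So
  the sum is at least $(\omega_0/2)\,p_j/(2m)$.  Replacing $x^*\one_{V_j}$
  by $f_j$ changes $D_{\Pi_j}$ by at most the left hand side of
  \eqref{eq:approx}.  Therefore
  \[
    D_{\Pi_j}(f_j)\ge\frac{\omega_0p_j}{4m}-\frac{\omega_0p_j}{16m}-O(\tau)
    \ge\frac{\omega_0p_{m-1}}{8m}.
  \]
  Step~4 finds a candidate at least as good, and step~5 then gives
  $\E A(\psi)\ge\gamma_2$.
\end{proof}

\subsection{Larger Alphabets}

We now prove the upper bound in Theorem~\ref{thm:large}.  The algorithm is
simpler, because different bits of a variable can be set separately.  Fix
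the predicate $P$ built from the cyclic core, and fix
$\epsilon\in(0,1/2)$.  Let $T=2m+1$, and let $K$ be the constant of
Lemma~\ref{lem:decomp} for $\epsilon$ and $\kappa=\epsilon/(16m^2T)$.
Choose $\tau$ small in terms of these constants, and let $x^*$ satisfy a
$1-\delta$ fraction of the constraints, where $\delta=\tau/2$.  We run the
two procedures below and output the better result.

\paragraph{Many flagged constraints.}
Set all bits other than the $*$-bits to $0$.  Then
$A=16\E_CP(\psi(C))-1$ is a polynomial in the $*$-bits with no constant
term.  By \eqref{eq:W} and Lemma~\ref{lem:wrap}, its part of degree at most
$2$ is $(1-\beta\rho)\E_C\,q(y)$, where $\rho$ is the density of $F$.  By
solving an SDP, we maximize $\E[A_1(Z)+A_2(Z)]$ over Gaussian vectors with
$\E Z_v^2=1$.  If $x^*$ makes a $\tau/2$ fraction of the constraints
flagged, the optimum is at least $\frac34(3\tau-2\delta)\ge\tau$.
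Lemma~\ref{lem:linear}, with $\lambda$ small in terms of $\tau$, then gives
a constant advantage.  From now on we may assume that $x^*$ is legal on a
$1-\tau$ fraction of the constraints.

\paragraph{Few flagged constraints.}
Define $\pi$ by \eqref{eq:pi}, with the $T$ positions of the core in place
of the nodes.  For $i\in\Z_m$ define a signed graph $G_i$ as follows.  For
each constraint and each $j$ with $i\in S_j$, join the variable in position
$o$ to those in positions $o_j'$ and $o_j''$.  The sign of an edge is the
product of the signs that its two literals apply to bit $i$.  Its weight is
$1/(4mT)$ divided by the number of constraints.  Bit $i$ of $x^*$ has
energy at most $\tau$ in $G_i$.  Let $\Pi_i$ be the partition that
Lemma~\ref{lem:decomp} produces for $G_i$, starting from a single piece.
The probability that a constraint has an edge of some $G_i$ cut by $\Pi_i$
is at most $m\cdot4mT\kappa=\epsilon/4$.

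Let $Y_i$ be the piece of $\Pi_i$ containing the variable in position $o$
of a random constraint.  The $Y_i$ have joint entropy at most $\log n$.  By
Lemma~\ref{lem:entropy} we can find a $j$ with
$H(Y_j\mid(Y_i)_{i\in S_j})\le\alpha\log n$.

Call the pieces of the common refinement of $(\Pi_i)_{i\in S_j}$
\emph{cells}.  A piece $B'\in\Pi_j$ is \emph{heavy in} a cell $B$ if
$Y_j=B'$ has probability at least $n^{-\alpha-\epsilon}$, conditioned on
the variable in position $o$ lying in $B$.  (If that event has probability
zero, no piece is heavy in $B$.)  Let $V'$ be the set of variables whose
piece of $\Pi_j$ is heavy in their cell.  By Markov's inequality, the
variable in position $o$ lies in $V'$ with probability at least
$\epsilon/(\alpha+\epsilon)\ge\epsilon$.  So with probability at least
$\epsilon/2$ it lies in $V'$, and in the same cell as the variables in
positions $o_j'$ and $o_j''$.

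From here on only bit $j$ matters.  Let $x$ be bit $j$ of $x^*$, and let
$\ell_1,\ell_2,\ell_3$ be the Boolean literals given by bit $j$ in the
positions $o,o_j',o_j''$.  For a cell $B$ define the trilinear form
\[
  \Phi_B(f_1,f_2,f_3)=\E_C\Bigl[\one[\text{the variables of
  $\ell_1,\ell_2,\ell_3$ lie in $B$}]\cdot\frac16\sum_{\sigma}
  \prod_{i=1}^3f_{\sigma(i)}(\ell_i)\Bigr],
\]
where $\sigma$ ranges over the permutations of $[3]$.  On legal constraints
$x(\ell_1)x(\ell_2)x(\ell_3)=1$, and so
$\sum_B\Phi_B(x\one_{V'},x,x)\ge\epsilon/6-2\tau$.

A \emph{candidate} on $B$ is a function that vanishes outside $V'$ and
agrees on $B\cap B'$ with a member of $\Li_{B'}$, for each $B'$ heavy in
$B$.  Each cell has $2^{O(n^{\alpha+2\epsilon}\log n)}$ candidates.  By
Lemma~\ref{lem:decomp}, there is an $f$ that is a candidate on every cell
and has $\|f-x\one_{V'}\|_\pi^2\le K\tau+1/n$.  For small $\tau$,
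\[
  \sum_B\Phi_B(f,x,x)\ge\epsilon/6-2\tau-2T\sqrt{K\tau+1/n}\ge\epsilon/8 .
\]

Alon and Naor \cite{AN06} showed that the maximum of a bilinear form over
pairs of $\pm1$ vectors can be approximated in polynomial time within an
absolute constant factor.  In each cell we apply their algorithm to
$\Phi_B(f_1,\cdot,\cdot)$ for every candidate $f_1$, and keep the best
triple $(f_1^B,f_2^B,f_3^B)$.  Then
$\sum_B\Phi_B(f_1^B,f_2^B,f_3^B)=\Omega(\epsilon)$.

Independently for each cell, pick uniform signs $s_1,s_2,s_3$ with product
$1$, and set bit $j$ on $B$ to $-(s_1f_1^B+s_2f_2^B+s_3f_3^B)/3$.  Set all
other bits to $0$.  A monomial that meets more than one cell has mean zero.
Inside a cell, only the terms containing each of $s_1,s_2,s_3$ once
survive.  By item~3 of Lemma~\ref{lem:wrap}, the expected fraction of
satisfied constraints is
\[
  \frac1{16}\Bigl(1+\frac{2\theta}9\sum_B\Phi_B(f_1^B,f_2^B,f_3^B)\Bigr)
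  =\hat P(\emptyset)+\Omega(\theta\epsilon).
\]
Thus $e(P)\le\alpha+2\epsilon$.  As $P$ does not depend on $\epsilon$, we
get $e(P)\le\alpha$.

\section{Hardness}
\label{sec:hardness}

We describe instances as distributions over constraints with polynomial
support.  Rounding the probabilities turns them into multisets, and changes
all values by an arbitrarily small amount.  Throughout, $\V$ and $\D$ are
given by Theorem~\ref{thm:lin} for an input formula of length $L$.  The
constants in $O(\delta)$ depend only on $P$.

\subsection{Reduction to the Core}

\begin{lemma}\label{lem:reduce}
  Let $P$ be built from a core $(F,Q)$, and let $0<\alpha\le1$.  Suppose
  that for every $\delta>0$ we can construct in polynomial time a
  distribution on literals for the positions of the core, with
  $L^{1/\alpha+o(1)}$ variables in all and distinct variables in each
  tuple, such that:
  \begin{description}
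  \item[(Yes)] if the formula is satisfiable, some assignment gives a point
    of $F$ with probability $1-O(\delta)$;
  \item[(No)] otherwise, every assignment has $|\E Q|=O(\delta)$.
  \end{description}
  Then $P$ is approximation resistant and $e(P)\ge\alpha\cdot\esat$.
\end{lemma}

\begin{proof}
  Give each position of $y$ and $z$ its own copy of $\V$.  Fill $y$, and
  each triple of $z$, with an independent sample from $\D$.  Over the
  larger alphabet, these literals occupy the $*$-bits.

  If the formula is satisfiable, all these triples have product $1$ with
  probability $1-O(\delta)$.  By item~1 of Lemma~\ref{lem:wrap}, the
  instance is $(1-O(\delta))$-satisfiable.

  Otherwise, fix any assignment.  The product of each triple has
  expectation at most $\delta$ in absolute value.  By independence, each
  term $P_J\chi_J$ in Lemma~\ref{lem:wrap} contributes at most $\delta$ in
  absolute value.  Since negating two literals preserves $\D$, each $y_i$
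  and each $y_iy_{i'}$ has mean zero.  So both $\prod_i(1-y_i)$ and
  $1+y_1y_2y_3$ have mean $1\pm\delta$, and they are independent of $x$.
  By \eqref{eq:W}, the value of the assignment is
  $(1-\E Q)/16\pm O(\delta)=\hat P(\emptyset)\pm O(\delta)$.

  This proves that $\Gap_{\delta'}(P)$ is \NP-hard for every $\delta'>0$,
  with $n=L^{1/\alpha+o(1)}$ variables.  An algorithm for it with exponent
  $\alpha'$ would decide satisfiability in time
  $2^{L^{\alpha'/\alpha+o(1)}}$.  Hence $\alpha'\ge\alpha\cdot\esat$.
\end{proof}

\subsection{The Boolean Reduction}

The literals for the Boolean core are sampled as in Figure~\ref{fig:red}.
There is one variable for each possible name of a node other than the
root, so the number of variables is $L^{m+o(1)}$.  Different nodes of one
sample get different names.  Indeed, siblings differ either in the index
$i$ or in the sign of the last literal, and a name extends the names of its
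ancestors.

\begin{figure}[ht]
  \centering
  \fbox{\parbox{0.93\textwidth}{
    \begin{enumerate}
    \item Pick $u\in U$ as in $\D$, and independent uniform
      $f_1,\dots,f_r\in\bits^\Lambda$.
    \item For each nonempty $S\subseteq[r]$, sample a triple from $\D$
      conditioned on $\ell_1=\ell(u,\prod_{i\in S}f_i)$.  Place it in the
      positions $a_S,b_S,c_S$, each of which has its own copy of $\V$.
    \item Give the root the name $(u,f_1,\dots,f_r)$.
    \item For each internal node $\nu$, from the top down, sample an
      independent triple $(\ell_1,\ell_2,\ell_3)$ from $\D$.  Give the
      child $(\nu,i,s)$ the name $(\text{name of }\nu,\,i,\,s\ell_i)$, and
      place the variable with this name there, unnegated.
    \end{enumerate}
  }}
  \caption{Sampling the literals of the Boolean core.}
  \label{fig:red}
\end{figure}

For each $S$, the function $\prod_{i\in S}f_i$ is uniform and independent
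of $u$.  Hence every triple sampled in step~2 has distribution $\D$.

\subsubsection{Completeness}

Let $x$ and $\lab$ be as in Theorem~\ref{thm:lin}, and use $x$ on every
copy of $\V$.  A name at depth $j$ consists of $(u,f_1,\dots,f_r)$ followed
by $j$ indexed literals.  It determines the string
$g=(f_1(\lab(u)),\dots,f_r(\lab(u)))$.  If $g\in M_l$ for some $l\le j$,
give its variable the value under $x$ of the $l$th literal in the name.
Otherwise give it the value $g_1$.

Then $a_S=\prod_{i\in S}g_i$, and in particular the root has the value
$g_1$.  If $g\notin M_{j(\nu)}$, the children of $\nu$ have the same value
as $\nu$.  If $g\in M_{j(\nu)}$, the child $(\nu,i,s)$ has the value
$s\cdot x(\ell_i)$.  So the point lies in $F$ whenever $x$ satisfies all
the sampled triples, which happens with probability $1-O(\delta)$.

\subsubsection{Soundness}

Fix an assignment $\psi$.  By Theorem~\ref{thm:lin},
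$|\E[a_Sb_Sc_S]|\le\delta$ for every $S$.  For an internal node $\nu$,
condition on its name.  Then $d_{\nu,i}=h_i(\ell_i)$, where
\[
  h_i(\ell)=\tfrac12\bigl(\psi(\text{name of }\nu,i,\ell)
  -\psi(\text{name of }\nu,i,-\ell)\bigr).
\]
These functions are odd and take values in $[-1,1]$, and the triple sampled
at $\nu$ is independent of the name.  Hence
$|\E[d_{\nu,1}d_{\nu,2}d_{\nu,3}]|\le\delta$, and $|\E Q|=O(\delta)$.
Lemma~\ref{lem:reduce} with $\alpha=1/m$ completes the proof of
Theorem~\ref{thm:boolean}.

\subsection{The Cyclic Reduction}

Let $\alpha=r/m$, and let $N$ now be the least integer with
$N^r\ge2|\V|/\delta$.  By rounding probabilities to multiples of $N^{-r}$,
we obtain a map $\lit$ from $[N]^r$ to the support of $\ell_1$.  It takes
the uniform distribution to one within statistical distance $\delta$ of the
distribution of $\ell_1$.

The variables for position $o$ are the points $X\in[N]^{\Z_m}$.  Each of
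the positions $o_j'$ and $o_j''$ has its own variables $(X',v)$, with
$X'\in[N]^{\Z_m\setminus I_j}$ and $v\in\V$.  The total number of variables
is $L^{m/r+o(1)}$.

To sample the literals, pick a uniform $X$ and place it in position $o$.
For each $j$, sample $(\ell_2,\ell_3)$ from $\D$ conditioned on
$\ell_1=\lit(X|_{I_j})$.  Let $v$ be the variable of $\ell_2$.  Place
$(X|_{\Z_m\setminus I_j},v)$ in position $o_j'$, with bit $j$ negated if
$\ell_2$ is a negated literal.  Fill $o_j''$ from $\ell_3$ in the same way.
Each triple $(\ell_1,\ell_2,\ell_3)$ is within statistical distance
$\delta$ of $\D$.

\subsubsection{Completeness}

Set bit $i$ of $X$ to $x(\lit(X|_{I_i}))$.  For a variable $(X',v)$ of
position $o_j'$ or $o_j''$, set bit $j$ to $x(v)$, and for $i\in S_j$ set
bit $i$ to $x(\lit(X'|_{I_i}))$.  This is well defined because $I_i$ is
disjoint from $I_j$.  The other bits are arbitrary.  All the equalities in
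$F$ hold, and each of the $m$ parity conditions holds with probability at
least $1-2\delta$.

\subsubsection{Soundness}

Fix an assignment and an index $j$, and condition on the coordinates of $X$
outside $I_j$.  Then $o_j'[j]$ and $o_j''[j]$ are odd functions of $\ell_2$
and $\ell_3$.  Given $\ell_1$, the bit $o[j]$ is independent of
$(\ell_2,\ell_3)$, so we may replace it by its conditional expectation
$h_1(\ell_1)$.  Theorem~\ref{thm:lin} gives
$|\E[o[j]\,o_j'[j]\,o_j''[j]]|\le3\delta$.  Thus $|\E Q|=O(\delta)$, and
Lemma~\ref{lem:reduce} completes the proof of Theorem~\ref{thm:large}.

\end{document}
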